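\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\rank}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title{The classification of reflective modular forms in signature $(l,2)$ with $l\geq 13$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
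We determine all reflective modular forms on lattices of signature $(l,2)$ with $l\geq 13$, with no assumption on the lattice, the arithmetic group, the weight or the orders of the zeros. For $l\geq 15$ they are the powers of $27$ explicit Borcherds products, and a lattice carries at most one of them up to powers. This uniqueness fails for $l=13$ and $14$, where we describe all the additional forms. As an application, we prove that up to scaling exactly $84$ lattices with $l\geq 15$ have a reflective modular form.
\end{abstract}

\maketitle

\section{Introduction}
Reflective modular forms first arose in the work of Borcherds \cite{Bor98} and Gritsenko--Nikulin \cite{GN98} as denominators of generalized Kac--Moody algebras. They also account for many hyperbolic reflection groups of large rank \cite{Bor00}. Gritsenko and Nikulin asked for their classification in 1998.

Let $M$ be a lattice of signature $(l,2)$ with $l\geq 3$, and put $Q(x)=(x,x)/2$. Let $\Orth^+(M)$ be the group of isometries preserving the associated type IV domain. A vector $r$ with $Q(r)>0$ defines a divisor $r^\perp$ in the domain and a reflection $\sigma_r(x)=x-(x,r)r/Q(r)$. We call $r^\perp$ a \emph{mirror} of $M$ if $\sigma_r(M)=M$. A \emph{reflective modular form} on $M$ is a non-constant holomorphic modular form, with a character, for some finite-index subgroup of $\Orth^+(M)$, all of whose zeros lie on mirrors. These notions do not change when $M$ is rescaled.

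Wang \cite[Theorem 1.2]{Wan25} proved that such forms exist only for $l\leq 20$ and $l=22,26$. For $l=22,26$ he identified the lattice under two hypotheses: $M$ splits a hyperbolic plane $U$, and the form is a Borcherds product on $M$. Other classifications assume prime level \cite{Wan22}, or singular weight together with conditions on the lattice \cite{Sch06, Sch17, Dit19, DSW23, SWW26}. For arbitrary lattices and groups, Ma \cite{Ma18} and Li--Wang \cite{LW26} proved finiteness when the orders of the zeros are bounded, without obtaining a list.

We remove both hypotheses from Wang's theorem and extend the classification down to $l=13$. Write $[K]=K'/K$ for the discriminant form of an even lattice $K$, and put $u_p=[U(p)]$ and $u=u_2$. As usual, $D_1=A_1(2)$, $D_2=2A_1$ and $D_3=A_3$.

\begin{theorem}\label{MTH1}
Let $M$ be a lattice of signature $(l,2)$, $l\geq 13$, which has a reflective modular form. After rescaling, $M\otimes\QQ$ contains one of the $45$ even lattices $N$ of Table \ref{tab} in such a way that $\Orth(M)\subset\Orth(N)$. Each of these $N$ has a reflective Borcherds product $\Psi_N$ of the weight given in the table.
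\end{theorem}

\begin{table}[ht]
\caption{The lattices $N$, given by signature $(l,2)$ and discriminant form}\label{tab}
\renewcommand\arraystretch{1.15}
\[
\begin{array}{|c|l|c|l|}
\hline
l & [N] & k & \text{weight of }\Psi_N\\ \hline
26 & 0 & & 12\\
22 & {[D_4]} & & 24\\
20 & {[D_2]},\ [A_2] & & 42,\ 48\\
19 & {[D_1]},\ [A_1] & & 54,\ 75\\
18 & u^k & 0,\dots,5 & 4+128/2^k\\
17 & {[D_7]} & & 84\\
16 & {[D_6]}\oplus u^k & 0,\dots,4 & 6+96/2^k\\
16 & {[A_2\oplus D_4]} & & 60\\
15 & {[D_5]}\oplus u^k & 0,\dots,3 & 10+112/2^k\\
15 & {[D_4\oplus A_1]}\oplus u^k & 0,\dots,3 & 7+80/2^k\\ \hline
14 & {[D_4]}\oplus u^k\quad(*) & 0,\dots,3 & 16+128/2^k\\
14 & {[2A_2]}\oplus u_3^k & 0,\dots,3 & 3+81/3^k\\
14 & {[A_2\oplus D_2]} & & 78\\
13 & {[D_3]}\oplus u^k\quad(*) & 0,\dots,3 & 24+144/2^k\\
13 & {[3A_1]}\oplus u^k\quad(*) & 0,1,2 & 9+96/2^k\\
13 & {[A_2\oplus D_1]},\ [A_2\oplus A_1] & & 90,\ 111\\ \hline
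\end{array}
\]
\end{table}

Thus every reflective modular form with $l\geq13$ is reflective on one of these $N$, although its group may have large index in $\Orth^+(N)$. Our main theorem finds all such forms.

\begin{theorem}[see Theorem \ref{th:full}]\label{MTH2}
Let $N$ be in Table \ref{tab}, and let $F$ be a reflective modular form for an arbitrary finite-index subgroup of $\Orth^+(N)$.
\begin{enumerate}
\item If $N$ is not starred, then $F$ is a constant multiple of a power of $\Psi_N$.
\item If $N$ is starred, then a power of $F$ is the product of a power of $\Psi_N$ and at most two explicit Borcherds products of weight $0$.
\end{enumerate}
In particular, up to constants, powers and similarities, there are exactly $27$ reflective modular forms with $l\geq 15$. A lattice with $l\geq15$ has at most one reflective modular form up to constants and powers, and the bound $15$ is optimal.
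\end{theorem}

Uniqueness was previously known among the Borcherds products on a fixed lattice $U\oplus K$ \cite[Lemma 3.2]{Wan25}. From Theorem \ref{MTH2} we obtain the lattices themselves.

\begin{theorem}\label{MTH3}
Let $l\geq 15$. Up to scaling, the lattices of signature $(l,2)$ with a reflective modular form are the lattices $N\subset M\subset N'$, with $N$ in Table \ref{tab}, such that every $s\in[N]$ with $2s=0$ and $Q(s)=1/2$ lies in $M/N$ or is orthogonal to $M/N$. There are exactly $84$ of them up to scaling and isometry:
\[
\begin{array}{c|cccccccc}
l&15&16&17&18&19&20&22&26\\ \hline
\text{number}&33&23&3&12&5&5&2&1
\end{array}
\]
\end{theorem}

For $l=26$ and $22$ these are $\mathrm{II}_{26,2}$, $2U\oplus D_{20}$ and the dual of the latter. For $l=13,14$ a lattice has a reflective modular form exactly when it is stable under the reflections in the zeros of one of the forms of Theorem \ref{th:full}, but we have not enumerated those lattices. The range $l\leq 12$ is not treated here.

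The forms $\Psi_N$ come from standard constructions, and many of them appear in \cite{Bor00, Sch06, Gri18, Wan22}. The contribution of this paper is the completeness of the list. We often apply the valence formula to a combination of components of a vector-valued form whose worst poles cancel at most cusps. This idea is due to Scheithauer \cite{Sch17}, Dittmann \cite{Dit19} and Driscoll-Spittler--Scheithauer--Wilhelm \cite{DSW23}. To reach arbitrary finite-index subgroups, we average a divisor over the stabilizer of a single root. The average retains the multiplicity along that root, and Bruinier's converse theorem applies to it.

Section \ref{sec:tools} introduces reduced lattices and the estimates for poles, and Section \ref{sec:construction} constructs the $\Psi_N$. Theorems \ref{MTH1}, \ref{MTH2} and \ref{MTH3} are proved in Sections \ref{sec:one}, \ref{sec:two} and \ref{sec:three}.

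\section{Reduced lattices and poles of inputs}\label{sec:tools}
From now on $l\geq 13$ and $n=l-2\geq 11$. A \emph{$2$-root} is a lattice vector with $Q=1$.

\subsection{Reduced lattices}
For a discriminant form $A$ we write $A_{(p)}$ for its $p$-part and $x_{(p)}$ for the $p$-part of $x\in A$. We put
$$
Y_p=\{x\in A: px=0,\ pQ(x)=0\},\qquad Y=Y_2,\qquad S=\{s\in Y: Q(s)=1/2\}.
$$
Then $Y_p$ is a quadratic space over $\FF_p$. We call $A$ \emph{split} if $A=A^{\rm an}\oplus\bigoplus_p u_p^{k_p}$ with $A^{\rm an}$ anisotropic.

We recall the anisotropic forms (see e.g.\ \cite{BEF16}). For odd $p$, an anisotropic $p$-group is $p$-elementary of length at most $2$. For each signature $m$ modulo $8$ there are two anisotropic $2$-groups:
\begin{equation}\label{eq:aniso}
\begin{aligned}
&[D_m], &&\text{to be replaced by $0$ if $m\equiv 0$};\\
&[D_{m-1}\oplus A_1], &&\text{to be replaced by $[A_1]$ if $m\equiv 1$ and by $[E_7]$ if $m\equiv 7$}.
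\end{aligned}
\end{equation}
It follows that if $A$ is split of odd signature, then $Y$ has index $2$ in $A_{(2)}$. Its orthogonal complement in $A_{(2)}$ is $\{0,w\}$, and one of the following holds:
\begin{itemize}
\item[(a)] $Q(w)=\pm1/4$, and $Q$ has denominator $4$ on $A_{(2)}\setminus Y$;
\item[(b)] $Q(w)=1/2$, and $Q$ has denominator $8$ on $A_{(2)}\setminus Y$.
\end{itemize}

An even lattice $N$ of signature $(l,2)$ is \emph{reduced} if $[N]$ is split and $\dim Y_p\leq (l+2)/2$ for all $p$. The next lemma is a variant of a classical reduction (cf.\ \cite[Lemma 3.1]{Ma18}).

\begin{lemma}\label{lem:reduce}
\begin{enumerate}
\item For every $M$ there is a reduced lattice $N$ in a rescaling of $M\otimes\QQ$ with $\Orth(M)\subset\Orth(N)$.
\item A reduced lattice $N$ splits $2U$ and is determined by $l$ and $[N]$. If $\lambda\in N'$ has positive norm, then $N_\lambda=\{x\in N:(x,\lambda)=0\}$ also splits $2U$.
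\end{enumerate}
\end{lemma}
\begin{proof}
(1) Among the even $\Orth(M)$-stable lattices in rescalings of $M\otimes\QQ$, choose $N$ with $A=[N]$ of least order. The preimage of $Y_p$ in $N'$, rescaled by $p$, is another such lattice. Its discriminant group has order $|A|\,p^{\,l+2-2\dim Y_p}$, which gives the bound on $\dim Y_p$.

The subgroup $\{x\in Y_p: Q(x)=0,\ (x,Y_p)=0\}$ defines an $\Orth(M)$-stable even overlattice, so it is trivial. Hence $Y_p$ is the sum of $u_p^{k_p}$ and an anisotropic space. The complement of $\bigoplus u_p^{k_p}$ in $A$ has no isotropic element of prime order, so it is anisotropic.

(2) The length of $[N]$ is at most $\max_p\dim Y_p+1\leq l/2+2$, and that of $[N_\lambda]$ is at most $l/2+3$. For both lattices the rank exceeds the length by at least $5$. An indefinite even lattice whose rank exceeds the length by at least $3$ splits $U$ and is unique in its genus \cite[\S 1.13]{Nik80}. We apply this twice.
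\end{proof}

\subsection{Inputs}
Let $A$ have signature $n$ modulo $8$. An \emph{input of type $(A,n)$} is a weakly holomorphic modular form
$$
f=\sum_{x\in A}f_xe_x,\qquad f_x=f_{-x}=\sum_{m\in\ZZ-Q(x)}c(x,m)q^m,
$$
of weight $-n/2$ for the Weil representation, with rational principal part. If $A=[P]$ for an even lattice $P$ of signature $(l,2)$, we call $f$ an input on $P$. A multiple of $f$ then has a Borcherds product \cite[Theorem 13.3]{Bor98}. Up to that multiple, its weight is $c(0,0)/2$ and its divisor is the divisor $\Div(f)$ with multiplicity $\sum_{d\geq1}c(d\lambda,-d^2Q(\lambda))$ along $\lambda^\perp$, for $\lambda$ primitive in $P'$.

We use the converse in the following form. Let $P=U\oplus K$, where $K$ splits $U$, and let $e,e'$ be an isotropic basis of the first summand with $(e,e')=1$. Let $E(P)$ be the group generated by the Eichler transvections $t(e,a)$ and $t(e',a)$, $a\in K$.
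\begin{itemize}
\item[(C)] If the divisor of a meromorphic modular form is $E(P)$-invariant and is supported on the mirrors of some lattice in $P\otimes\QQ$, then it equals $\Div(f)$ for a unique input $f$ on $P$.
\end{itemize}
Indeed, $E(P)$ is transitive on the primitive vectors of $P'$ with given norm and given class in $[P]$ \cite[Proposition 3.3]{GHS09}. So the divisor is a finite combination of Heegner divisors. A product of translates of the form is modular for the discriminant kernel and has a multiple of the same divisor. As $P$ splits $2U$, this product is a Borcherds product \cite[Theorem 5.12]{Bru02}. Finally, the divisor determines the principal part of $f$, which determines $f$ in negative weight.

We call an input \emph{reflective} if each of its polar terms has the form $q^{-1/T}e_x$ with $T\in\ZZ_{>0}$ and $Tx=0$. Its divisor is then supported on mirrors. We call it \emph{normalized} if moreover $c(0,-1)=1$. For an isotropic subgroup $H\subset A$, the \emph{push-forward} of $f$ is the input of type $(H^\perp/H,n)$ with components $\sum_{h\in H}f_{x+h}$. It is reflective, or normalized, whenever $f$ is (cf.\ \cite[Lemma 3.3]{Wan25}).

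The case $P=N$ of the next lemma is essentially \cite[Lemma 2.1]{Wan25}.

\begin{lemma}\label{lem:poles}
Let $P\subset N$ be even lattices of signature $(l,2)$ such that $P$ splits $U$. Let $f$ be an input on $P$ whose divisor is supported on the mirrors of $N$. Then every polar term of $f$ has the form $q^{-1/T}e_x$ with $T\in\ZZ_{>0}$ and $Tx\in N$. If a prime $p$ divides the order of $x$ modulo $N'$, then $p^2\mid T$.
\end{lemma}
\begin{proof}
Let $c(x,-m)\neq0$ with $m>0$, and take $d$ maximal with $c(dx,-d^2m)\neq0$. Choose $y\in dx+P$ with $Q(y)=d^2m$ and $(y,e)=1$. Then $y^\perp$ has nonzero multiplicity, so $\sigma_y(e)=e-y/Q(y)\in N$. Write $y/Q(y)=ar$ with $a\in\ZZ_{>0}$ and $r$ primitive in $N$, and put $t=Q(r)$. Then $Q(y)=1/(a^2t)$, and $ay=r/t$ lies in $N'$ because $\sigma_r$ preserves $N$. Thus $m=1/T$ with $T=(ad)^2t$, and $adx\equiv r/t \bmod P$. Both claims follow.
\end{proof}

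\subsection{The valence formula}
Let $h$ be a weakly holomorphic modular form of weight $-\kappa$ on a congruence subgroup of $\Mp_2(\ZZ)$. Let $\mu(h)$ be the mean, over the cosets $g$, of the order of the pole of $h|g$ in $q$, counted as $0$ if there is no pole. The valence formula for the product of all $h|g$ gives
\begin{equation}\label{eq:valence}
\mu(h)<\kappa/12\quad\Longrightarrow\quad h=0.
\end{equation}
For a combination of components of an input the threshold is $n/24\geq 11/24$.

We represent the cosets by matrices $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c>0$. The proportion of cosets with $p\mid c$ is $1/(p+1)$. The proportions with $c\equiv2$ and $c\equiv 0 \bmod 4$ are both $1/6$. Conditions at different primes are independent.

Let $f$ be an input on $P$ and $A=[P]$. By Shintani's formula \cite[Proposition 1.1]{Bru02}, we have $f_x|g=\gamma_g\sum_{z\in A}G(x,z)f_z$, where $\gamma_g$ depends only on $g$ and
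$$
G(x,z)=\sum_{r\in P/cP}\exp\Big(-2\pi i\,\frac{aQ(x+r)-(x+r,z)+dQ(z)}{c}\Big).
$$

\begin{lemma}\label{lem:weil}
\begin{enumerate}
\item Let $v\in P'$ have $p$-power order in $A$. If $(v,z)$ and all $Q(v)+(x+r,v)$, $r\in P$, lie in $c\ZZ_p$, then $G(x+v,z)=G(x,z)$.
\item If $G(x,z)\neq0$, then $(z-ax,y)\equiv acQ(y) \bmod 1$ for all $y\in A$ with $cy=0$.
\item For $t\in A_{(p)}$ put $h_t=\sum_x\beta_xf_{x+t}$, where the $\beta_x$ are constants and $x$ runs over the elements of order prime to $p$. If $h_t=0$ for all $t$ outside a subgroup $X\subset A_{(p)}$, then $h_{t+s}=h_t$ for all $s\in A_{(p)}$ orthogonal to $X$. In particular, if $A_{(p)}\neq0$ and $h_t=0$ for all $t\neq0$, then $h_0=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Multiply $v$ by an integer which is $1$ modulo its order and highly divisible by the other primes dividing $2c|A|$. Its class is unchanged, and the numbers in the hypothesis now lie in $c\ZZ$. So the two sums agree term by term.

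(2) Substitute $r+cy$ for $r$.

(3) Take $g$ congruent to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo a high power of $p$, and to $1$ modulo high powers of the other primes dividing $2|A|$. Then $t\mapsto h_t|g$ is a multiple of the Fourier transform of $t\mapsto h_t$, so it is invariant under translation by $s$.
\end{proof}

For a positive definite even lattice $K$, put $\Theta_K=\sum_{\ell\in K'}q^{Q(\ell)}e_\ell$. It transforms like an input for the discriminant form $[K](-1)$.

\begin{lemma}\label{lem:divide}
Let $K=A_1$ or $E_6$. Let $\theta_0,\theta_1$ be the components of $\Theta_K$ at $0$ and at a generator $1$ of $[K]$. Let $f$ be an input of type $([K](-1)\oplus C,n)$ which is invariant under $-1$ on the first summand. Suppose that all
$$
\omega_y=\theta_0f_{(1,y)}-\theta_1f_{(0,y)},\qquad y\in C,
$$
have pole order less than $(n-\rank K)/24$. Then $f=\Theta_K\otimes f'$ for an input $f'$ of type $(C,n+\rank K)$.
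\end{lemma}
\begin{proof}
The $\omega_y$ are determinants, so they are the components of a vector-valued form of weight $(\rank K-n)/2$. They vanish by \eqref{eq:valence}. The Wronskian of $\theta_0,\theta_1$ is a nonzero multiple of $\eta^6$ or $\eta^{16}$, so these series have no common zero. Hence $f'_y=f_{(0,y)}/\theta_0=f_{(1,y)}/\theta_1$ is holomorphic on the upper half-plane.
\end{proof}

\section{The construction of the forms $\Psi_N$}\label{sec:construction}

\begin{proposition}\label{prop:exist}
Every $N$ in Table \ref{tab} has a normalized reflective input $f^N$ with non-negative integral coefficients, whose Borcherds product $\Psi_N$ has the stated weight. The polar terms $q^{-1/T}e_x$ of $f^N$ satisfy
$$
(T,\ord x)\in\{(1,1),(2,2),(3,3),(4,2),(8,4)\},
$$
and $q^{-1/2}e_s$ occurs for every $s\in S$.
\end{proposition}
\begin{proof}
(I) For the eleven entries without a parameter, in the order of the table, take $\Theta_K/\Delta$ with
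$$
K=0,\ D_4,\ D_6,\ E_6,\ D_7,\ E_7,\ D_9,\ E_6\oplus D_4,\ E_6\oplus D_6,\ E_6\oplus D_7,\ E_6\oplus E_7.
$$
The nonzero vectors of $K'$ of norm less than $2$ have norm $1$, $4/3$, $3/2$ or $7/4$, and order $2$, $3$, $2$ or $4$ respectively. Each class in $S$ contains a vector of norm $1$. The weight is $12$ plus half the number of $2$-roots of $K$.

(II) For $(A,n)=(u^k,16)$ put $p=2$, $\phi=\eta(\tau)^{-8}\eta(2\tau)^{-8}$ and $\beta=2^{5-k}$. For $([2A_2]\oplus u_3^k,12)$ put $p=3$, $\phi=\eta(\tau)^{-6}\eta(3\tau)^{-6}$ and $\beta=3^{3-k}$. Inducing $\phi e_0$ from $\Gamma_0(p)$ to $\SL_2(\ZZ)$, as in \cite{Bor00, Sch06}, gives the input
$$
\phi(\tau)e_0+\beta\sum_{x\in A}\phi_x e_x,
$$
where $\phi_x$ is the part of $\phi(\tau/p)$ with exponents in $\ZZ-Q(x)$. Its principal part is $q^{-1}e_0+\beta\sum_{Q(x)=1/p}q^{-1/p}e_x$. The weight is $4(1+\beta)$ for $p=2$ and $3(1+\beta)$ for $p=3$.

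(III) Let $f$ be the input of type $(u^j,16)$ from (II), with $j\leq5$, and choose $K$ and $j$ as follows.
$$
\begin{array}{c|cccccc}
K&D_2&D_3&3A_1&D_4&D_5&5A_1\\
j&k+1&k+1&k+2&k+2&k+1&k+3\\ \hline
L&D_6&D_5&D_4\oplus A_1&D_4&D_3&3A_1
\end{array}
$$
The classes of integral norm form a subgroup $J\subset[K]$. Embed $J$ isometrically in $u^j$, and let $H\subset u^j\oplus[K](-1)$ be the graph of the embedding. Then $H^\perp/H\cong[L]\oplus u^k$. We define $f^N$ as the push-forward of $f\otimes\Theta_K$.

The term $q^{-1}e_0$ of $f$ is multiplied only by vectors of $K'$ orthogonal to $J$. The nonzero ones of norm less than $2$ have norm $1$ or $3/2$ and order $2$. The terms $q^{-1/2}e_x$ give poles only with vectors of norm $0$, $1/2$ or $3/4$. These give $T=2,4,8$, on classes of order $2,2,4$. Every element of $S$ is represented by some $(x,0)$ with $Q(x)=1/2$, so it occurs. The weight is $4+2^{7-j}+\nu_2/2+2^{4-j}\nu_1$, where $\nu_2$ counts the $2$-roots of $K$ and $\nu_1$ counts the vectors of norm $1$ in $K'$.
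\end{proof}

\section{A proof of Theorem \ref{MTH1}}\label{sec:one}
In this section $A$ is split, unless stated otherwise. We first treat inputs without the term $q^{-1}e_0$. For $n\geq12$ the argument is that of \cite[Lemma 3.1]{Wan25}.

\begin{lemma}\label{lem:sym}
Let $f$ be a reflective input of type $(A,n)$ with $c(0,-1)=0$. Then $f_0=0$. If $n=12$, then $\eta^{12}f$ is a constant vector supported on $S$. If $n\geq13$, or if $n=11$ and $A$ satisfies {\rm(b)}, then $f=0$.
\end{lemma}
\begin{proof}
The form $\eta^{12}f$ is holomorphic of weight $6-n/2$, which settles $n\geq12$. Let $n=11$.

In case (a), Lemma \ref{lem:weil}(2) shows that for even $c$ only the $f_z$ with $z_{(2)}\in\{0,w\}$ occur in $f_0|g$. Such $z$ are not in $S$, so $T\geq3$. Hence $\mu(f_0)\leq\frac13\cdot\frac13+\frac23\cdot\frac12=\frac49<\frac{11}{24}$.

In case (b), let $x_{(2)}\notin Y$. For even $c$, Lemma \ref{lem:weil}(2) with $y=w$ shows that only the $f_z$ with $z_{(2)}\notin Y$ occur in $f_x|g$, and for these $8\mid T$. Hence $\mu(f_x)\leq\frac13\cdot\frac18+\frac23\cdot\frac12=\frac38$, and $f_x=0$. Lemma \ref{lem:weil}(3) now gives $f_{x+w}=f_x$ for all $x$. When $x_{(2)}\in Y$, the exponents of these two series differ by $1/2$ modulo $1$. So $f=0$.
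\end{proof}

\begin{lemma}\label{lem:odd}
Suppose that there is a normalized reflective input $f$ of type $(A,n)$, and that $k_p>0$ for an odd prime $p$. Then $n=12$ and $A=[2A_2]\oplus u_3^k$.
\end{lemma}
\begin{proof}
Choose a nonzero isotropic $v\in A_{(p)}$. For $t$ of order prime to $p$ put $h_t=f_t-f_{t+v}$. Then $h_0=q^{-1}+\cdots$, and no other $h_t$ contains $q^{-1}$. If $p\nmid c$, then by Lemma \ref{lem:weil}(1) every pole of $h_t|g$ has $p\mid T$. Thus
$$
\mu(h_t)\leq\frac1{p+1}+\frac p{p+1}\cdot\frac1p=\frac2{p+1}.
$$
Taking $t=0$ gives $p=3$ and $n\leq12$.

Suppose that $n=11$, and let $t\in A_{(2)}\setminus Y$. If $4\mid c$, then by Lemma \ref{lem:weil}(2) with $y=w$ every pole of $h_t|g$ has $4\mid T$. So $\mu(h_t)\leq\frac12(\frac56+\frac16\cdot\frac14)=\frac7{16}<\frac{11}{24}$, and $h_t=0$. Lemma \ref{lem:weil}(3) gives $h_0=h_w$, which is false.

So $n=12$. Suppose that a prime $p'\neq3$ divides $|A|$, and let $0\neq t\in A_{(p')}$. If $2|A_{(p')}|$ divides $c$, then every pole of $h_t|g$ has $p'\mid T$, by Lemma \ref{lem:weil}(2). Hence $\mu(h_t)<1/2$ and $h_t=0$. Lemma \ref{lem:weil}(3) gives $h_0=0$, which is again false. Thus $A$ is a $3$-group of signature $4$, and $A^{\rm an}=[2A_2]$.
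\end{proof}

To control $A^{\rm an}$ we attach a root system to the input, following \cite{Wan25}. The first identity below is the Coxeter number condition used there (cf.\ \cite[Proposition 2.6]{Gri18}), at a cusp of type $E_8\oplus L$. At such a cusp there is also an identity of degree six.

\begin{lemma}\label{lem:moments}
Let $L$ be any positive definite even lattice of rank $n-8$, and let $f$ be a normalized reflective input of type $([L],n)$. For $Z\in L\otimes\CC$ write $Z^{2j}=(Z,Z)^j$, and put
$$
c(\ell)=c(\ell,-Q(\ell)),\qquad \Sigma_j(Z)=\sum_{\ell\in L'}c(\ell)(\ell,Z)^j.
$$
\begin{enumerate}
\item We have $\Sigma_2=60Z^2$ and $\Sigma_6=\frac54Z^2\Sigma_4-15Z^6$.
\item Suppose that $L\otimes\QQ=V_1\oplus V_2$ is an orthogonal sum of nonzero spaces, and that $c(\ell)$ is supported on $V_1\cup V_2$. Then $\Sigma_4=36Z^4$ and $\Sigma_6=30Z^6$ on $V_1$.
\item We cannot have $L=D_m\oplus L_1$ with $L_1\neq0$ and $m\geq5$. The same holds for $m=3$ if $L_1'$ has no vector of norm $1/4$.
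\end{enumerate}
\end{lemma}
\begin{proof}
(1) The series $\psi=\sum_{\ell\in L'}f_\ell\, q^{Q(\ell)}e^{(\ell,Z)}$ is a Jacobi form of weight $-4$. Put $s=Z^2/24$. The part of degree $j$ in $Z$ of
$$
e^{-sE_2}\psi=e^{-s}\Big(q^{-1}+24s+\sum_\ell c(\ell)e^{(\ell,Z)}\Big)+O(q)
$$
is modular of weight $j-4$ for $\SL_2(\ZZ)$. For $j=0$ it is $E_4^2/\Delta=q^{-1}+504+\cdots$, so $\Sigma_0=504$. For $j=2$ it is $-sE_4E_6/\Delta=-s(q^{-1}-240+\cdots)$, so $\Sigma_2=1440s$. For $j=6$ the weight is $2$, so the constant term vanishes. This reads $\Sigma_6/720-s\Sigma_4/24+288s^3=0$.

(2) We have $\Sigma_j(Z_1+Z_2)=\Sigma_j(Z_1)+\Sigma_j(Z_2)$ for $j>0$. Compare the terms of bidegree $(4,2)$ and $(6,0)$ in (1).

(3) A nonzero $\ell$ with $c(\ell)\neq0$ is a $2$-root of $L$ or has norm $2/T\leq1$. Use the usual coordinates on $D_m$. Then $\ell$ lies in $L_1'$, or equals $\pm\varepsilon_i$, or equals $\pm\varepsilon_i\pm\varepsilon_j$. In the last case $c(\ell)=1$. So (2) applies, but the coefficient of $z_1^2z_2^2$ in $\Sigma_4$ is $24$ instead of $72$.
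\end{proof}

\begin{lemma}\label{lem:aniso}
Let $A$ be anisotropic, and let $f$ be an $\Orth(A)$-invariant normalized reflective input of type $(A,n)$. Then $n\leq24$ and $A\neq[E_7]$. Moreover $A=[A_2]^j\oplus A_{(2)}$ for some $j\leq2$, and $c(x,-1/3)=27$ for the nonzero elements $x$ of each summand $[A_2]$.
\end{lemma}
\begin{proof}
Applying \eqref{eq:valence} to $f_0$ gives $n\leq24$. The length of $A$ is at most $3$, and it equals $3$ only at the prime $2$, in which case $A$ splits off $[A_1]$. By Nikulin's existence theorem \cite[Theorem 1.10.1]{Nik80}, there is a positive definite even lattice $L$ of rank $n-8$ with $[L]=A$. Fix any such $L$.

Let $R$ be the root system of all $r/Q(r)$, where $r\in L$ is primitive and $\sigma_r\in\Orth(L)$. If $\ell\neq0$ and $c(\ell)\neq0$, then $\sigma_\ell\in\Orth(L)$ and $\ell/Q(\ell)=br$ for such an $r$ and an integer $b>0$. As $(\ell,r)=2/b$ is an integer, $\ell\in R\cup\frac12R$. The formula for $\Sigma_2$ shows that $R$ has full rank. So $L'$ lies between the root lattice and the weight lattice of $R$. In particular, half a root can lie in $L'$ only in type $A_1$, or for a long root of type $C_m$. The function $c(\ell)$ is invariant under the Weyl group.

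Consider a simply laced component of rank at least $2$, with Coxeter number $h$. On it $c(\ell)$ is a nonzero constant. In the usual coordinates of an $A_2$ subsystem take the isotropic vector $Z=(1,\zeta,\zeta^2)$, where $\zeta=e^{2\pi i/3}$. Up to a common factor, $(\ell,Z)^6$ equals $-27$ for the six roots of the subsystem, $1$ for $6(h-3)$ further roots, and $0$ for the rest. Since $\Sigma_6(Z)=0$, we get $h=30$. As $\rank L\leq 16$, this excludes components $A_m$ with $m\geq2$, $E_6$ and $E_7$. Taking $L=E_7$ or $E_7\oplus E_8$ shows that $A\neq[E_7]$.

The index of the root lattice in the weight lattice is now a power of $2$. So for odd $p$ the lattice $L'\otimes\ZZ_p$ is the orthogonal sum of the spans of the components. Let $x$ be the norm of the long roots of a component; note that $2/x\in\ZZ$. Unless the type is $G_2$, its span is a unimodular $\ZZ_p$-lattice rescaled by $x$. As $A_{(p)}$ has length at most $2$, components of rank at least $3$ contribute nothing to $A_{(p)}$.

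Since $\rank L\geq3$, Lemma \ref{lem:moments}(2) applies to each component of rank at most $2$. Let $m_i$ be the sum of $c(\ell)(\ell,\ell)^i$ over its span.
\begin{itemize}
\item Type $A_1$. Here $(m_1,m_2,m_3)=(60,36,30)$, and the norms are $x$ and $x/4$. Thus $m_3-\frac54xm_2+\frac14x^2m_1=0$, which gives $x=1$ or $2$.
\item Type $C_2$. Let $b$ be the value of $c(\ell)$ on the short roots, and take coordinate axes along the long roots. The coefficients of $z_1^2z_2^2$ in $\Sigma_4$ and of $z_1^4z_2^2$ in $\Sigma_6$ give $bx^2=48$ and $bx^3=96$. So $x=2$.
\item Type $G_2$. Averaging over the unit circle gives $(m_1,m_2,m_3)=(120,96,96)$, and the norms are $x$ and $x/3$. Thus $5x^2-16x+12=0$. The root $6/5$ is impossible, so $x=2$.
\end{itemize}
Hence only components $G_2$ contribute to the odd part of $A$. Each of them splits off a summand $A_2$ of $L$. On this summand the formula for $\Sigma_2$ reads $6+2b=60$, where $b$ is the value on the short roots. So $b=27$.
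\end{proof}

\begin{proposition}\label{prop:list}
If $A$ is split and there is a normalized reflective input $f$ of type $(A,n)$, then $(n+2,A)$ occurs in Table \ref{tab}, with $k\geq0$ allowed to be arbitrary.
\end{proposition}
\begin{proof}
We use induction on $|A|$. By Lemma \ref{lem:odd} we may assume that $A=A^{\rm an}\oplus u^k$. Average $f$ over $\Orth(A)$. Lemma \ref{lem:aniso} then applies to its push-forward to $A^{\rm an}$.

Suppose first that $A$ is a $2$-group. Put $m=n-8$, so that $3\leq m\leq16$. We apply Lemma \ref{lem:moments}(3) to push-forwards of $f$.
\begin{itemize}
\item If $A^{\rm an}$ is in the first line of \eqref{eq:aniso}, the lattice $D_{m-8}\oplus E_8$ excludes $m=11,13,14,15$.
\item If $A^{\rm an}$ is in the second line, then $A^{\rm an}\neq[E_7]$, and the lattice $D_{m-1}\oplus A_1$ leaves only $m=3,5,9$.
\item Let $k\geq1$, and push forward to $A^{\rm an}\oplus u$. In the remaining cases with $m\geq9$, this is the discriminant form of the lattice $D_8\oplus L_1$ of rank $m$, where $L_1=A_1,D_1,D_2,D_4$ or $E_8$. For $m=7$ it is $[D_7]\oplus u\cong[D_3\oplus D_4]$. So $k=0$ in these cases.
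\end{itemize}
What is left are exactly the $2$-groups in the table.

Otherwise $A=[A_2]\oplus C$, where $C$ is split and has no isotropic element of order $3$. Note that $[A_2]=[E_6](-1)$. Pushing forward along a $2$-group does not change the coefficients of $q^{-1/3}$ on $A_{(3)}$. Therefore $f_{(1,0)}=27q^{-1/3}+\cdots$, and every other pole of any $f_{(1,y)}$ has order at most $1/6$. For $K=E_6$ we have $\theta_0=1+O(q)$ and $\theta_1=27q^{2/3}+\cdots$. So the terms $q^{-1/3}$ cancel in the forms $\omega_y$ of Lemma \ref{lem:divide}, and these have pole order at most $1/6<(n-6)/24$.

Thus $f=\Theta_{E_6}\otimes f'$. As $f'_y$ and $f_{(0,y)}$ have the same principal part, $f'$ is a normalized reflective input of type $(C,n+6)$. By induction $(n+8,C)$ is one of the six entries of the table with $l\geq19$. Adding $[A_2]$ to them gives the entries $[A_2]$, $[A_2\oplus D_4]$, $[A_2\oplus D_2]$, $[2A_2]$, $[A_2\oplus D_1]$ and $[A_2\oplus A_1]$.
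\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH1}]
Choose $N$ as in Lemma \ref{lem:reduce}. The given form is reflective on $N$, and a product of its translates is a reflective form for $\Orth^+(N)$. By (C) and Lemma \ref{lem:poles}, this product comes from a reflective input $f$ on $N$. Its weight is positive, so $f_0\neq0$. Lemma \ref{lem:sym} gives $c(0,-1)\neq0$, so Proposition \ref{prop:list} applies to a multiple of $f$. The condition $\dim Y_p\leq(l+2)/2$ gives the stated ranges of $k$. Existence is Proposition \ref{prop:exist}.
\end{proof}

\section{The full version of Theorem \ref{MTH2} and its proof}\label{sec:two}
Fix $N$ in Table \ref{tab} and put $A=[N]$. Let $\Gamma\subset\Orth^+(N)$ be the discriminant kernel. Let $\cU$ be the $\QQ$-span of those divisors of meromorphic modular forms, for all finite-index subgroups of $\Orth^+(N)$, which are supported on mirrors of $N$.

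\subsection{Products of weight zero}
Let $B=[D_4]\oplus u^{b-1}$ with $b\geq1$. Let $\cV(B)$ be the space of functions $\varphi:B\to\QQ$ which vanish on the isotropic elements and satisfy
$$
\sum_{y\in B}(-1)^{2(x,y)}\varphi(y)=2^b\varphi(x)\qquad\text{for all }x\in B.
$$
In particular $\sum_y\varphi(y)=0$. The conditions say exactly that $\eta^{-12}\varphi$ is an input of type $(B,12)$. So $\cV(B)$ is the sign-isotypic part of the Weil representation of $\SL_2(\FF_2)$. Elements of order $1,2,3$ have traces $4^b,-2^b,1$, and hence
$$
\dim\cV(B)=d(b):=(2^b+1)(2^b+2)/6.
$$
The group $\Orth(B)$ is transitive on the non-isotropic elements. So for each of them some $\varphi\in\cV(B)$ does not vanish there.

Let $P$ be an even lattice with $(l,[P])=(14,B)$ or $(13,B\oplus[E_7])$. Let $\cW(P)$ be the space of divisors of the reflective inputs
$$
\eta^{-12}\varphi\quad(l=14),\qquad \eta^{-12}\varphi\otimes\Theta_{A_1}\quad(l=13),\qquad\varphi\in\cV(B).
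$$
The corresponding Borcherds products have weight $0$. This defines $\cW(N)$ for $A=[D_4]\oplus u^k$ with $l=14$, and for $A=[3A_1]\oplus u^k$. In both cases $B=Y$ and $b=k+1$.

Let $N_Y$ be the preimage of $Y$ in $N'$, and put $N^*=N_Y(2)$. Suppose that $N$ is starred and that $A$ is $[D_4]\oplus u^k$ or $[D_3]\oplus u^k$. Then $2N_Y=N\cap2N'$. The map $x\mapsto x/2$ embeds $B=N/2N_Y$, with the form $Q/2$, as a non-degenerate subgroup of $[N^*]$, and $\dim B=14-2k$. Orders and signatures show that $B\cong[D_4]\oplus u^{6-k}$, and that $[N^*]$ is $B$ or $B\oplus[E_7]$ respectively. The same construction applied to $N^*$ returns $\frac12N$ up to scaling, so $\Orth(N^*)=\Orth(N)$. Thus $\cW(N^*)\subset\cU$.

\begin{lemma}\label{lem:W}
In these two families $\dim\cW(N^*)=d(7-k)$, and $\cW(N^*)$ has no nonzero $\Gamma$-invariant element. If $\lambda^\perp$ is a mirror and $\lambda\in N_Y'$ is primitive in $N'$, then some element of $\cW(N^*)$ has nonzero multiplicity along $\lambda^\perp$.
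\end{lemma}
\begin{proof}
Here all $2$-roots $r$ of $N$ are primitive in $N'$, so they form one $\Gamma$-orbit. The divisor attached to $\varphi$ has multiplicity $\varphi(r+2N_Y)$ along $r^\perp$. Every non-isotropic class $x$ of $B$ contains a $2$-root. Indeed, after an Eichler transvection we may assume that $(x,e)$ is odd, and adding even multiples of $e'$ and $e$ we reach $(x,e)=Q(x)=1$. This proves the first two claims, since $\sum\varphi=0$.

The vector $\lambda$ is a $2$-root, or else $l=13$, $\lambda\in w+N$ and $Q(\lambda)=1/2$. The multiplicity along $\lambda^\perp$ is $\varphi(s)$ or $2\varphi(s)$ respectively, where $s$ is the $B$-component of $\lambda/2\in[N^*]$. In both cases $s$ is non-isotropic.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{th:full}
We have $\cU=\QQ\Div(\Psi_N)\oplus\cW$, where $\cW=0$ if $N$ is not starred, and otherwise $\cW$ is as follows.
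$$
\begin{array}{c|c|c|c}
l&A&\cW&\dim\cW\\ \hline
14&{[D_4]}\oplus u^k&\cW(N)\oplus\cW(N^*)&d(k+1)+d(7-k)\\
13&{[D_3]}\oplus u^k&\cW(N^*)&d(7-k)\\
13&{[3A_1]}\oplus u^k&\cW(N)&d(k+1)
\end{array}
$$
Up to constants and rational powers, the reflective modular forms on $N$ correspond bijectively to the rays of nonzero effective divisors in $\cU$. These divisors span $\cU$.
\end{theorem}

We write mirrors as $\lambda^\perp$ with $\lambda$ primitive in $N'$, and we let $\Gamma_\lambda$ be the stabilizer of $\lambda$ in $\Gamma$.

\begin{lemma}\label{lem:zonal}
\begin{enumerate}
\item A $\Gamma$-stable subspace $\cU_0\subset\cU$ which contains $\cU^{\Gamma_\lambda}$ for every mirror $\lambda^\perp$ equals $\cU$.
\item Every $D\in\cU^{\Gamma_\lambda}$ is the divisor of an input on a finite-index sublattice $P\subset N$ containing $N_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Any element of $\cU$ generates a finite-dimensional representation of a finite quotient of $\Gamma$. In it choose a $\Gamma$-stable complement $\mathcal C$ to the intersection with $\cU_0$. Suppose that $D\in\mathcal C$ has nonzero multiplicity along $\lambda^\perp$. Its average over $\Gamma_\lambda$ has the same multiplicity there, and lies in $\mathcal C\cap\cU_0=0$. This is a contradiction, so $\mathcal C=0$.

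(2) By Lemma \ref{lem:reduce} we can write $N_\lambda=U\oplus K$, where $K$ splits $U$. The stabilizer of $D$ has finite index in $\Gamma$. So it contains $t(e,r)$ and $t(e',r)$ for some nonzero $r\in N\cap\QQ\lambda$. It also contains $t(e,a)$ and $t(e',a)$ for $a\in K$, because these fix $\lambda$. Since $t(e,a)$ and $t(e',a)$ are additive in $a$, the divisor $D$ is invariant under $E(P)$ for $P=N_\lambda\oplus\ZZ r$. Now apply (C).
\end{proof}

We regard an input on $P$ as a $P$-periodic function $x\mapsto f_x$ on $N\otimes\QQ$ supported on $P'$. An input on an even overlattice of $P$ is then also an input on $P$, with the same divisor.

\begin{lemma}\label{lem:descent}
Let $P$ and $f$ be as in Lemma \ref{lem:poles}. Then $f$ is an input on an overlattice of $P$ whose index in $N$ is a power of $2$. It is an input on $N$ itself if $n\geq13$, or if $3$ divides $|A|$, or if no component of $f$ contains $q^{-1}$.
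\end{lemma}
\begin{proof}
Let $H$ be the $p$-part of $N/P$. Suppose that $h=f_x-f_{x+v}$ vanishes for all $x\in H^\perp$ and $v\in H$. The functions supported on $H^\perp$ and constant on the cosets of $H$ form a subrepresentation of $\CC[P'/P]$. The orthogonal projection of $f$ to it is the restriction of $f$ to $H^\perp$. The remainder is a modular form supported outside $H^\perp$. By Lemma \ref{lem:poles} its poles have order at most $1/p^2$, so it vanishes by \eqref{eq:valence}. Thus $f$ is an input on the overlattice defined by $H$.

It remains to estimate $\mu(h)$. If $p\nmid c$, then by Lemma \ref{lem:weil}(1) only the $f_z$ with $z\notin H^\perp$ occur in $h|g$, and their poles have $p^2\mid T$. Hence
$$
\mu(h)\leq\frac1{p+1}+\frac p{p+1}\cdot\frac1{p^2}=\frac1p.
$$
So $h=0$ if $p$ is odd or $n\geq13$. We may now assume that $N/P$ is a $2$-group and $p=2$.

If $q^{-1}$ does not occur in $f$, then $\mu(h)\leq\frac13\cdot\frac12+\frac23\cdot\frac14=\frac13$, so $h=0$. Finally, suppose that $3$ divides $|A|$. If $x_{(3)}\neq0$ and $3\mid c$, then by Lemma \ref{lem:weil}(2) all poles of $h|g$ have $3\mid T$. So $\mu(h)\leq\frac12(\frac34+\frac14\cdot\frac13)=\frac5{12}$ and $h=0$. Lemma \ref{lem:weil}(3) extends this to $x_{(3)}=0$.
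\end{proof}

\begin{proof}[Proof of Theorem \ref{th:full}]
Put $\cU_0=\QQ\Div(\Psi_N)+\cW$. This space is $\Gamma$-stable. By Lemma \ref{lem:W} and the uniqueness in (C), the sum is direct and $\cW$ has the stated dimension.

\emph{Step 1: every reflective input $f$ on $N$ has its divisor in $\cU_0$.} Subtracting a multiple of $f^N$, we may assume that $c(0,-1)=0$. Lemma \ref{lem:sym} leaves the following cases.
\begin{itemize}
\item $n=12$. Then $f=\eta^{-12}\varphi$ with $\varphi$ supported on $S$. If $3$ divides $|A|$, then $f=0$ by Lemma \ref{lem:weil}(3). Otherwise $\Div(f)\in\cW(N)$.
\item $n=11$ and $A=[A_2\oplus A_1]$. Here $S$ is empty. So all poles have order at most $1/3$, and $f=0$.
\item $n=11$ and $A=[3A_1]\oplus u^k=[A_1](-1)\oplus Y$. The forms $\omega_y$ of Lemma \ref{lem:divide} have pole order at most $1/4<10/24$. So $f=\Theta_{A_1}\otimes f'$, where $f'$ has weight $-6$ and pole order at most $1/2$. Then $\eta^{12}f'$ is constant, and $\Div(f)\in\cW(N)$.
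\end{itemize}

\emph{Step 2: unstarred lattices.} Here $n\geq13$ or $3$ divides $|A|$. By Lemmas \ref{lem:zonal}(2), \ref{lem:descent} and \ref{lem:poles}, every element of $\cU^{\Gamma_\lambda}$ is the divisor of a reflective input on $N$. Step 1 and Lemma \ref{lem:zonal}(1) give $\cU=\cU_0$.

\emph{Step 3: starred lattices.} Let $D\in\cU^{\Gamma_\lambda}$. Then $D=\Div(f)$ for an input $f$ on some $P\supset N_\lambda$ whose index in $N$ is a power of $2$. The term $q^{-1}$ occurs in $f_x$ only for $x\in N$. Let $\alpha_D(x)$ be its coefficient, which depends linearly on $D$. If $\alpha_D$ is constant on $N$, then Lemma \ref{lem:descent} applies to $f-\alpha_Df^N$, and Step 1 gives $D\in\cU_0$.

Let $x,v\in N$ and $h=f_x-f_{x+v}$. For odd $c$ the poles of $h|g$ have order at most $1/4$, as in Lemma \ref{lem:descent}. Suppose that
\begin{equation}\label{eq:cond}
G(x,z)=G(x+v,z)\qquad\text{whenever } z\in N \text{ and } c\equiv2\bmod4.
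\end{equation}
Then $\mu(h)\leq\frac16+\frac16\cdot\frac12+\frac23\cdot\frac14=\frac5{12}$, so $h=0$. By Lemma \ref{lem:weil}(1), condition \eqref{eq:cond} holds for all $v\in2N_Y$. So $\alpha_D$ is a function on $N/(N_\lambda+2N_Y)$. Pairing with $\lambda$ shows that this group has order $2$ if $\lambda\in N_Y'$ and is trivial otherwise. We may therefore assume that $\lambda\in N_Y'$.

Let $A=[3A_1]\oplus u^k$. Then $N_Y'/N=\{0,w\}$ with $Q(w)=3/4$. Since $1/Q(\lambda)$ is an integer, $\lambda\in N$. As $(N,\lambda)=\ZZ$, we can choose $y\in w+N$ orthogonal to $\lambda$, and then $2y\in P$. Lemma \ref{lem:weil}(2) for this $y$ shows that both sides of \eqref{eq:cond} vanish, for all $v\in N$. So $\alpha_D$ is constant.

In the other two families, $\alpha_D$ is constant on a subspace of $\cU^{\Gamma_\lambda}$ of codimension at most $1$. This subspace lies in $\cU_0$ and consists of divisors of inputs on $N$, which are $\Gamma$-invariant. By Lemma \ref{lem:W}, averaging a suitable element of $\cW(N^*)$ over $\Gamma_\lambda$ gives a nonzero element of $\cW(N^*)\cap\cU^{\Gamma_\lambda}$, and this element is not $\Gamma$-invariant. Hence $\cU^{\Gamma_\lambda}\subset\cU_0$. In all three families Lemma \ref{lem:zonal}(1) now gives $\cU=\cU_0$.

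By the Koecher principle a modular form is determined up to a constant by its divisor, which gives the bijection. By Proposition \ref{prop:exist}, $\Psi_N$ vanishes on the support of every $D\in\cW$. So $j\Div(\Psi_N)+D$ is effective for large $j$, and the effective divisors span $\cU$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH2}]
Part (2) follows at once from Theorem \ref{th:full}. In (1) we have $\Div(F)=j\Div(\Psi_N)$. Here $j$ is a positive integer, because $\Psi_N$ has a simple zero along $(e+e')^\perp$. Table \ref{tab} has $27$ entries with $l\geq15$, and those with the same $l$ have distinct weights. All reflective forms on a lattice $M$ are reflective on one and the same $N$, which gives uniqueness. For the starred lattices $\dim\cU>1$, so uniqueness fails for $l=13$ and $14$.
\end{proof}

\begin{remark}
Constructions (I) and (III) in Section \ref{sec:construction} are quasi-pullbacks \cite{Ma19}. By Theorem \ref{th:full}, all inputs in (II) except the last of each family also equal $\Theta_K/\Delta$. For $p=2$ take $K=E_8$, $D_8$, $2D_4$, the Nikulin lattice and $E_8(2)$. For $p=3$ take $2E_6$, the overlattice of $6A_2$ with glue vector $(1,\dots,1)$, and the Coxeter--Todd lattice. Thus every $\Psi_N$ is obtained by quasi-pullbacks from one of the three forms of singular weight in Table \ref{tab}, which have $l=26$, $18$ and $14$.
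\end{remark}

\section{A proof of Theorem \ref{MTH3}}\label{sec:three}
Let $l\geq15$, and let $W_N$ be the group generated by the reflections in the zeros of $\Psi_N$. By Theorems \ref{MTH1} and \ref{MTH2}, the lattices with a reflective modular form are, up to scaling, the $W_N$-stable lattices in $N\otimes\QQ$.

\begin{lemma}\label{lem:sandwich}
Every $W_N$-stable lattice $M$ has a rational multiple between $N$ and $N'$.
\end{lemma}
\begin{proof}
Write $N=U\oplus K$ and $K=U\oplus L$. For $x\in K$ consider the $2$-root $r_x=e'+x+(1-Q(x))e$. Its reflection lies in $W_N$, and
$$
(r_x,r_y)=2-Q(x-y),\qquad r_x+r_y-r_0-r_{x+y}=(x,y)e.
$$
By the second identity the $r_x$ generate $N$. We have $(L,L)=\ZZ$, since the length of $[L]$ is less than $\rank L$. So the same identity shows that $K$ is generated by $2$-roots.

Put $I_x=(M,r_x)$. Stability gives $I_xr_x\subset M$, so $I_x=I_y$ whenever $Q(x-y)=1$. Hence all $I_x$ coincide, and after multiplying $M$ by a rational number they equal $\ZZ$. Then $N\subset M\subset N'$.
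\end{proof}

\begin{proof}[Proof of Theorem \ref{MTH3}]
We must find the $W_N$-stable subgroups $X=M/N$ of $A=[N]$. Consider the polar terms in Proposition \ref{prop:exist}. Those with $T=1$ or $4$ give reflections in $2$-roots, which act trivially on $A$. Those with $T=3$ act as $-1$ on $A_{(3)}$ and trivially on $A_{(2)}$, so they preserve every subgroup. Those with $T=2$ or $8$ give exactly the maps $x\mapsto x+2(x,s)s$ with $s\in S$. So $X$ is stable if and only if $S\subset X\cup X^\perp$. This proves the first assertion.

To count the lattices, join two elements of $S$ when they are not orthogonal. Each connected component must lie in $X$ or in $X^\perp$, and $X_{(3)}$ is arbitrary. The $2$-part $X_{(2)}$ can always be $0$, $Y^\perp$, $Y$ or $A_{(2)}$, with complements taken in $A_{(2)}$. We determine the other possibilities.

Suppose that $Y$ is non-degenerate. Then $S$ is connected and spans $Y$, unless $Y=u$ or $u^2$. For $Y=u$ there is one further subgroup, generated by the single element of $S$. For $Y=u^2=[D_4]\oplus[D_4]$ the further subgroups are the two summands.

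Otherwise $A=[D_m]\oplus u^k$ with $4\nmid m$, and $Y^\perp=\{0,w\}$ with $w\in S$. The set $S$ maps bijectively onto the symplectic space $Y/Y^\perp$, so its components are $\{w\}$ and, if $k\geq1$, the rest. For $k\geq2$ the rest spans $Y$, because an anisotropic space over $\FF_2$ has dimension at most $2$. For $k=1$ it spans a subgroup $V\cong[D_4]$, and the further subgroups are $V$ and $V^\perp$.

The least weight of a reflective form is a similarity invariant, so different $N$ give different lattices. For fixed $N$, the two choices of $X_{(3)}$ are distinguished over $\ZZ_3$. Over $\ZZ_2$ we use the sequence of ranks of the Jordan components, up to a shift. Replacing $X$ by $X^\perp$ reverses this sequence. With $\rho=l+2$ and $y=\dim Y$, the sequences are as follows.
$$
\begin{array}{l|c|c}
A_{(2)}&X_{(2)}=0&X_{(2)}=Y^\perp\\ \hline
Y&(\rho-y,\,y)&(\rho-y,\,y)\\
Y\oplus[A_1]&(\rho-y-1,\,y+1)&(1,\,\rho-y-1,\,y)\\
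{[D_m]}\oplus u^k,\ m\equiv2\bmod4&(\rho-y-1,\,y+1)&(\rho-y+1,\,y-1)\\
{[D_m]}\oplus u^k,\ m\text{ odd}&(\rho-y,\,y-1,\,1)&(\rho-y+1,\,y-1)
\end{array}
$$
Distinct subgroups among $0,Y^\perp,Y,A_{(2)}$ give the same sequence only when $2y=\rho$, that is, for $(l,k)=(18,5)$ and $(16,4)$. There $N_Y(2)$ and $N$ are even $2$-elementary lattices with the same invariants, so they are isometric. Thus $X=0$ and $X=Y$ give similar lattices, and so do their complements.

For $A=u$ the further subgroup gives the sequence $(20)$. For $A=u^2$ both further subgroups give $(2,16,2)$, and they are exchanged by $\Orth(N)$, which surjects onto $\Orth(A)$ \cite[Theorem 1.14.2]{Nik80}. For $[D_6]\oplus u$ both give $(2,14,2)$, but the odd Jordan component comes last for $V$ and first for $V^\perp$. For $[D_5]\oplus u$ they give $(2,14,0,1)$ and its reverse.

In the order of Table \ref{tab}, the numbers of similarity classes are therefore
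\begin{gather*}
l=26:\ 1,\qquad l=22:\ 2,\qquad l=20:\ 3+2,\qquad l=19:\ 3+2,\\
l=18:\ 1+3+3+2+2+1,\qquad l=17:\ 3,\\
l=16:\ (3+6+4+4+2)+4,\qquad l=15:\ (3+6+4+4)+(4+4+4+4).
\end{gather*}
Their sum is $84$.
\end{proof}

\end{document}
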